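\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
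\newcommand{\eps}{\epsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Id}{\operatorname{Id}}

\title{Physical Measures and Rates of Mixing \\ in Deterministic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Homogenization compares a deterministic fast-slow system with a stochastic differential equation over a bounded interval of slow time. We describe the deterministic system over infinite time, at a fixed small scale separation~$\eps$. If the limiting equation on $\T^d$ satisfies a condition of H\"ormander type, then almost every orbit equidistributes for a single invariant measure, and correlations decay on the time scale $\eps^{-2}$. The decay is exponential when the fast dynamics is Axiom~A, a dispersing billiard or a H\'enon-like attractor, and has the optimal polynomial exponent for intermittent maps. It follows that homogenization holds uniformly in time. We assume no smoothness in the fast variable, no conservation of volume, and nothing about Lyapunov exponents.
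\end{abstract}

\section{Introduction}
\label{sec:intro}

Much work has been devoted to deriving stochastic differential equations (SDEs) from deterministic chaos. The standard model is the fast-slow system
\begin{align} \label{eq:fs}
x_{n+1}=x_n+\eps^2a_\eps(x_n,y_n)+\eps b(x_n)v(y_n), \qquad y_{n+1}=Ty_n,
\end{align}
where $T$ is a chaotic map and $v$ has mean zero. Homogenization theorems assert that $x_{[t\eps^{-2}]}$ converges weakly to the solution of an SDE as $\eps\to0$. They are now available for large classes of nonuniformly hyperbolic maps~\cite{CFKMZ,FV22,GM13,KM16,KKM22,MS11}. Antoniou \& Melbourne~\cite{AM19} obtained convergence rates when the slow variable is scalar. Later rates, for homogenization or for the underlying invariance principle, can be found in~\cite{FV25,FK,LW}.

These results concern a bounded interval of slow time. In practice, however, the SDE is used to predict long-time averages and relaxation times of~\eqref{eq:fs} for a fixed small $\eps$, and it is not evident that such quantities exist. The system has $d=\dim x$ almost neutral directions, whose Lyapunov exponents may be positive, negative or zero. No convergence rate on bounded intervals can decide the matter: the walk $x_{n+1}=x_n\pm\eps$ on the circle has a continuum of ergodic components whenever $\eps$ is rational. The problem of passing from the diffusion limit to the ergodic theory of the deterministic system is discussed by Dolgopyat~\cite{Dolgopyat05} and Liverani~\cite{Liverani18}.

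In this paper, we solve this problem for~\eqref{eq:fs} with $x\in\T^d$, $d\ge1$, under a nondegeneracy condition on the coefficients of the SDE. The fast dynamics can be any mixing map modelled by a Young tower with tails $O(n^{-p})$, $p>2$. We show that for every sufficiently small $\eps$, almost every orbit equidistributes for one invariant measure $\nu_\eps$. Its slow marginal converges to the stationary law of the SDE, so the limits $\eps\to0$ and $n\to\infty$ commute.

For towers with exponential tails, we obtain decay of correlations at the rate $Ce^{-c\eps^2n}$, with $C$ and $c$ independent of $\eps$. For an example with polynomial tails, take the intermittent map~\cite{LSV99}
\begin{align} \label{eq:LSV}
T(y)=\begin{cases} y(1+2^\gamma y^\gamma) & y\in[0,\frac12) \\ 2y-1 & y\in[\frac12,1] \end{cases}.
\end{align}
Throughout the diffusive range $\gamma\in(0,\frac12)$, we obtain the rate $C(\eps^2n)^{-(\frac1\gamma-1)}$. Both the time scale and the exponent are optimal.

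\begin{rmk}
(a) The closest results for fast-slow systems that we know of have $d=1$ and a smooth expanding circle map as fast dynamics (which is allowed to depend on $x$). Uniqueness and quantitative mixing are proved in~\cite{DFF,DL16} for a nonzero averaged drift, under a sign condition on the central exponent. Castorrini \& Liverani~\cite{CL22} prove that there are finitely many physical measures, with exponential decay for the mixing ones. They use transversality of unstable directions. This mechanism is unavailable here, since $v$ is only H\"older and may be locally constant.
\\[.75ex]
(b) For dissipative partially hyperbolic diffeomorphisms, the classical theory~\cite{ABV,BV} requires the central exponents to have one sign. Carrasco {\em et al.}~\cite{COSY} obtain finiteness of physical measures from expansion on average and a gap condition on the exponents.
\\[.75ex]
(c) Our method is closest to that of DeWitt \& Dolgopyat~\cite{DD}. For independent volume-preserving diffeomorphisms, they show that average expansion of covectors gives quasicompactness on Sobolev spaces of small index; see also Tsujii~\cite{Tsujii23}. We take this idea from them. Here we have to dispense with both volume preservation and independence. The first is replaced by boundedness of the transition density of the SDE. For the second, we average each frequency band over its own time window, of length logarithmic in the frequency as in~\cite{Dolgopyat98}.
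\end{rmk}

The paper is arranged as follows. Section~\ref{sec:main} contains the hypotheses and the main results. In Section~\ref{sec:prelim}, we recall a renewal coding of the fast dynamics and study the limiting stochastic flow. Section~\ref{sec:chain} establishes loss of memory for weakly dependent random diffeomorphisms, and this is applied to fast-slow systems in Section~\ref{sec:fs}. Examples are given in Section~\ref{sec:ex}.

\vspace{-2ex}
\paragraph{Notation}
We write $a\ll b$ or $a=O(b)$ if $|a|\le Cb$ with $C$ independent of $\eps$ and of all time variables. The norm on the Sobolev space $H^s=H^s(\T^d)$ is given by $\|\phi\|_s^2=\sum_{k\in\Z^d}\langle k\rangle^{2s}|\hat\phi(k)|^2$, where $\langle k\rangle=(1+|k|^2)^{\frac12}$. We set $\int\phi=\hat\phi(0)$.

Let $\cD$ be the group of $C^2$ diffeomorphisms $g$ of $\R^d$ such that $g-\Id$ is $\Z^d$-periodic. It acts on $\T^d$, and on densities by $g_*\phi=(\phi/\det Dg)\circ g^{-1}$. The {\em size} $[g]$ is the largest of the supnorms of the first and second derivatives of $g$ and $g^{-1}$. The inverse transpose of $Dg$ is denoted $Dg^{-\top}$.

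\section{Statement of the main results}
\label{sec:main}

Let $(\Lambda,d_\Lambda)$ be a bounded separable metric space and let $T:\Lambda\to\Lambda$ be a map with mixing invariant probability measure $\mu$. We call $T$ {\em nonuniformly hyperbolic of order~$p$} if $(T,\mu)$ is modelled by a Young tower~\cite{Young98,Young99} whose return time has tails $O(n^{-p})$. The tower may be expanding, as in~\cite[Section~2]{AM19}, or hyperbolic, as in~\cite{CDKM,FV22}. Exponential contraction along stable leaves is not required. We assume throughout that $p>2$, and define
\[
r(s)=\begin{cases} e^{-cs} & \text{if the return time has exponential tails} \\ (1+s)^{-(p-1)} & \text{otherwise}\end{cases}.
\]
Here $c>0$ is independent of $\eps$, and may be decreased finitely many times in the proofs.

\vspace{-1ex}
\paragraph{Regularity conditions:} Fix $\eta\in(0,1]$. We suppose that $v:\Lambda\to\R^{d'}$ is $C^\eta$ with $\int_\Lambda v\,d\mu=0$, and that $b:\T^d\to\R^{d\times d'}$ is $C^\infty$. Also, $a_\eps:\T^d\times\Lambda\to\R^d$ converges uniformly to $a_0$ as $\eps\to0$, and $\sup_{\eps,x}\|\partial_x^\beta a_\eps(x,\cdot)\|_{C^\eta}<\infty$ for every multi-index $\beta$.

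\vspace{1ex}
System~\eqref{eq:fs} is generated by the map $F_\eps:\T^d\times\Lambda\to\T^d\times\Lambda$,
\[
F_\eps(x,y)=(f_y(x),Ty), \qquad f_y(x)=x+\eps^2a_\eps(x,y)+\eps b(x)v(y).
\]
For small $\eps$ we have $f_y\in\cD$. Let $b_i$ be the columns of $b$ and let $\bar a(x)=\int_\Lambda a_0(x,y)\,d\mu(y)$. The following result is due to~\cite{CFKMZ,FV22,KM16,KKM22}.

\begin{lemma} \label{lem:homog}
The limits
\[
\Sigma=\lim_{n\to\infty}\frac1n\sum_{0\le i,j<n}\int_\Lambda v\circ T^i\otimes v\circ T^j\,d\mu, \quad
E=\lim_{n\to\infty}\frac1n\sum_{0\le i<j<n}\int_\Lambda v\circ T^i\otimes v\circ T^j\,d\mu
\]
exist. If $x_0$ is fixed and $y_0$ has law $\mu$, then $x_{[t\eps^{-2}]}$ (lifted to $\R^d$) converges weakly, in the uniform topology on bounded time intervals, to the solution of
\begin{align} \label{eq:SDE}
dX=\Big\{\bar a+\sum_{i,j}E_{ij}(b_i\cdot\nabla)b_j\Big\}(X)\,dt+b(X)\Sigma^{\frac12}\,dW, \quad X(0)=x_0,
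\end{align}
where $W$ is a standard Brownian motion in $\R^{d'}$. \qed
\end{lemma}

\subsection{The nondegeneracy condition}

Write~\eqref{eq:SDE} in Stratonovich form $dX=V_0(X)\,dt+\sum_{i=1}^{d'}V_i(X)\circ dW_i$. A vector field $V$ on $\T^d$ has the cotangent lift $\widetilde V(x,\xi)=(V(x),-DV(x)^\top\xi)$, which induces a vector field $\widehat V$ on $\T^d\times\R\P^{d-1}$. We call the SDE {\em nondegenerate} if
\begin{itemize}
\item[(H1)] $\widehat V_1,\dots,\widehat V_{d'}$ and their iterated Lie brackets span the tangent space at every point of $\T^d\times\R\P^{d-1}$.
\item[(H2)] There is no smooth function $Q>0$ on $\T^d\times(\R^d\setminus\{0\})$ with $Q(x,s\xi)=|s|Q(x,\xi)$ and $\widetilde V_iQ=0$ for $0\le i\le d'$.
\end{itemize}

\begin{rmk} \label{rmk:H}
(a) For $d=1$, condition (H1) says that $V_1,\dots,V_{d'}$ have no common zero. Condition (H2) then says that $V_0,\dots,V_{d'}$ are not all constant multiples of one vector field.
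\\[.75ex]
(b) For $d\ge2$, condition (H2) follows from (H1), so there is no restriction on the drift. Indeed, given $Q$, the average of $\xi\otimes\xi$ over $\{Q(x,\cdot)\le1\}$ is a Riemannian metric for which the $V_i$ are Killing fields. By (H1), the identity component of its isometry group is transitive on $\T^d$ and has dimension at least $2d-1$. But a compact connected Lie group acting transitively and effectively on $\T^d$ is a $d$-torus~\cite{MS43}.
\end{rmk}

\subsection{Physical measures and rates of mixing}

Let $\mu_0=\Leb\times\mu$. Let $\cH$ be the space of observables $\Psi:\T^d\times\Lambda\to\R$ with
\[
\|\Psi\|_\cH=\sup_x\|\Psi(x,\cdot)\|_{C^\eta}+\sup_y\Lip\Psi(\cdot,y)<\infty.
\]

\begin{thm} \label{thm:main}
Let $T$ be nonuniformly hyperbolic of order $p>2$. Suppose that the regularity conditions hold and that the SDE~\eqref{eq:SDE} is nondegenerate. Then there exist $\eps_0,C>0$ such that for every $\eps\in(0,\eps_0]$, the map $F_\eps$ has a mixing invariant probability measure $\nu_\eps$ with the following properties.
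\begin{itemize}
\item[(a)] For $\mu_0$-almost every $z$, the measures $n^{-1}\sum_{j=0}^{n-1}\delta_{F_\eps^jz}$ converge weakly to $\nu_\eps$.
\item[(b)] For both $\nu=\mu_0$ and $\nu=\nu_\eps$, and all $\Psi_1,\Psi_2\in\cH$, $n\ge0$,
\[
\Big|\int\Psi_1\;\Psi_2\circ F_\eps^n\,d\nu-\int\Psi_1\,d\nu\int\Psi_2\,d\nu_\eps\Big|\le C\|\Psi_1\|_\cH\|\Psi_2\|_\cH\; r(\eps^2n).
\]
\end{itemize}
\end{thm}

\begin{cor} \label{cor:unif}
In the setting of Theorem~\ref{thm:main}, the marginal of $\nu_\eps$ on $\T^d$ converges weakly as $\eps\to0$ to the unique stationary law of~\eqref{eq:SDE}. Moreover, suppose that $x_0=X(0)$ has a Lipschitz density and is independent of $y_0\sim\mu$. Then
\[
\lim_{\eps\to0}\;\sup_{n\ge0}\big|\E\,\psi(x_n)-\E\,\psi(X(\eps^2n))\big|=0
\quad\text{for all continuous $\psi:\T^d\to\R$.}
\]
\end{cor}

\begin{rmk}
(a) If $\mu$ is absolutely continuous, then Theorem~\ref{thm:main}(a) says that $\nu_\eps$ is a physical measure whose basin has full $\mu_0$-measure. For SRB measures with uniformly exponentially contracting stable leaves, the basin extends along these leaves. Indeed, if $y'$ is on the leaf of $y$, then the telescoping argument in Proposition~\ref{prop:boundary} gives a $C^1$ diffeomorphism $H$ such that the orbits of $(x,y')$ and $(Hx,y)$ are asymptotic.
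\\[.75ex]
(b) By Lemma~\ref{lem:homog}, the time scale $\eps^{-2}$ cannot be shortened. Since $T$ is a factor of $F_\eps$, the exponent $p-1$ cannot be increased in general~\cite{Gouezel04}. We do not give a rate in $\eps$ in Corollary~\ref{cor:unif}.
\end{rmk}

\section{Renewal coding and stochastic flows}
\label{sec:prelim}

In this section, we collect the facts that we need about the fast dynamics and about the limiting SDE.

\subsection{Renewal coding}

Let $\cA$ be a countable alphabet with a fully supported probability measure $P$ and an integrable {\em height} $h:\cA\to\Z^+$. Set $D=\gcd h$. A {\em tiling} is a partition of $\Z$ into intervals labelled by letters, where a tile with label $\ell$ has length $h(\ell)$. We use the stationary renewal law on tilings whose tiles start at points of $D\Z$. That is, the tile containing $0$ has label $\ell$ with probability proportional to $h(\ell)P(\ell)$, its position is uniform among those allowed, and all other labels are independent with law $P$.

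\begin{prop} \label{prop:code}
There exist $\cA$, $P$, $h$ as above, $\theta\in(0,1)$, and a map $\pi$ from tilings to $\Lambda$ (defined almost everywhere) with the following properties. Let $y_n$ be the image under $\pi$ of the tiling translated by $-n$.
\begin{itemize}
\item[(a)] $y_{n+1}=Ty_n$, and $y_n$ has law $\mu$, for all $n\in\Z$.
\item[(b)] If two tilings share the tile containing $n$ and $j$ further tiles on each side, then $d_\Lambda(y_n,y_n')^\eta\ll\theta^j$.
\item[(c)] $P(h>n)=O(n^{-p})$, and $h$ has exponential tails if the return time does.
\end{itemize}
\end{prop}

\begin{proof}
This is due to Korepanov~\cite{Korepanov18} for expanding towers; the two-sided version is in~\cite{CDKM}. In these references the law of the tiling is invariant under all translations. Conditioning on the tiles starting in $D\Z$ gives $y_n$ a $T^D$-invariant law bounded by $D\mu$. This law is $\mu$ since $T$ is mixing.
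\end{proof}

By (b), H\"older functions of $y_n$ extend by continuity to all tilings. For $l\le n$, define $f_{l,n}=f_{y_{n-1}}\circ\dots\circ f_{y_l}$, the {\em map across} $[l,n)$. The chain rule and Gronwall's inequality give
\begin{align} \label{eq:crude1}
\|f_{l,n}^{\pm1}-\Id\|_{C^4}\ll \eps(n-l)e^{C\eps(n-l)}.
\end{align}
Similarly, if two tilings share the tiles meeting $[l,n)$ and $j$ further tiles on each side, then
\begin{align} \label{eq:crude2}
\|f_{l,n}-f'_{l,n}\|_{C^3}\ll \theta^j\eps(n-l)e^{C\eps(n-l)}.
\end{align}

\subsection{The limiting flow}

Let $\Phi_t\in\cD$ be the stochastic flow of~\eqref{eq:SDE}. It is smooth in space, has independent increments, and $\sup_{s\le t}[\Phi_s]$ has moments of all orders~\cite[Chapter~4]{Kunita}.

\begin{prop} \label{prop:flow}
For each $t>0$, the process $(f_{0,[s\eps^{-2}]})_{s\le t}$ converges weakly to $(\Phi_s)_{s\le t}$ in the topology of uniform convergence with values in $C^2$.
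\end{prop}

\begin{proof}
Applying Lemma~\ref{lem:homog} to finitely many copies of the slow variable, we obtain joint convergence at any finite set of initial points. A map with bounded derivatives of orders $1,2,3$ is determined, up to a small $C^2$ error, by its values on a fine grid. Hence it suffices to show that these derivatives of $f_{0,n}$ are tight, uniformly in $n\le t\eps^{-2}$.

We use two facts from rough path theory. Define the superadditive function
\[
\varpi(l,n)=\eps^2(n-l)+\sup\sum_I\Big\{\Big|\eps\sum_{j\in I}v(y_j)\Big|^{\frac52}+\Big|\eps^2\sum_{i,j\in I,\,i<j}v(y_i)\otimes v(y_j)\Big|^{\frac54}\Big\},
\]
where the supremum is over partitions of $[l,n)$ into intervals $I$. First, $\varpi(0,[t\eps^{-2}])$ is tight, by the iterated moment bounds in~\cite{FV22,KKM22} and the Kolmogorov-type criterion in~\cite{CFKMZ}. Second, if $z_{n+1}=z_n+\eps H(z_n)v(y_n)+O(\eps^2)$ in a Euclidean space, where $H$ is bounded with bounded derivatives, then $|z_n-z_l|\ll\varpi(l,n)^{\frac25}$ whenever $\varpi(l,n)\le1$; see~\cite{CFKMZ,Davie}.

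The $3$-jet of $f_{l,n}$ at $x$ satisfies such a recursion for as long as the derivatives remain within $\frac12$ of those of $\Id$. Hence there is a constant $\varpi_0>0$, independent of $x$, such that they do so whenever $\varpi(l,n)\le\varpi_0$. By superadditivity, $f_{0,n}$ is a composition of at most $1+\varpi(0,n)/\varpi_0$ such maps and as many single steps. Tightness follows.
\end{proof}

Given $\delta\in(0,\frac12)$ and a random element $G$ of $\cD$, define
\[
A(G)=\sup_x\E\,(G_*1)(x), \qquad B(G)=\sup_x\sup_{|\xi|=1}\E\,|DG(x)^{-\top}\xi|^{-2\delta}.
\]

\begin{prop} \label{prop:limit}
Suppose that the SDE is nondegenerate. There exists $\delta\in(0,\frac12)$ such that for every $\kappa>0$ there is a time $t>0$ with $A(\Phi_t)B(\Phi_t)\le\kappa$ and $\|\E\,\Phi_{t*}\phi\|_{-\delta}\le\kappa\|\phi\|_{-\delta}$ whenever $\int\phi=0$.
\end{prop}

\begin{proof}
Let $\widehat\Phi_t$ be the induced flow on the compact connected manifold $\T^d\times\R\P^{d-1}$. By (H1), H\"ormander's theorem and the strong maximum principle~\cite{Bony,Hormander}, the diffusions on this manifold and on $\T^d$ have smooth positive transition densities. By Doeblin's theorem and the Chapman-Kolmogorov equation, these converge exponentially, with all derivatives in both variables, to smooth positive stationary densities. Hence $A(\Phi_t)$ is bounded for $t\ge1$, and the last assertion holds for all large $t$.

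To estimate $B(\Phi_t)$, we use the entropy argument of Baxendale~\cite{Baxendale}. Let $q$ be the stationary density on $\T^d\times\R\P^{d-1}$. For $z=(x,[\xi])$ with $|\xi|=1$, set $u_t(z)=\log|D\Phi_t(x)^{-\top}\xi|$. The Jacobian of $\widehat\Phi_t$ is $e^{-du_t}$, so $\int q\circ\widehat\Phi_t\;e^{-du_t}\,dz=1$. By Jensen's inequality,
\[
\int\big(\log q\circ\widehat\Phi_t-\log q-du_t\big)\,q\,dz\le0,
\]
with equality only if the integrand vanishes identically. By stationarity, the expectation of the left-hand side is $-d\chi t$, where $\chi=\E\int u_1q\,dz$. Hence $\chi\ge0$. If $\chi=0$, then the cotangent flow almost surely conserves $Q(x,\xi)=|\xi|\,q(x,[\xi])^{-1/d}$. By It\^o's formula, $\widetilde V_iQ=0$ for all $i\ge0$, contradicting (H2). So $\chi>0$.

By exponential ergodicity, $\E\,u_n=n\chi+O(1)$ uniformly in $z$. Choose $t_0$ with $\E\,u_{t_0}\ge1$ everywhere. Since $u_{t_0}$ has uniformly bounded exponential moments, $B(\Phi_{t_0})\le1-2\delta+O(\delta^2)<1$ for small $\delta$. Finally, $B(\Phi_{jt_0})\le B(\Phi_{t_0})^j\to0$ by independence of the increments.
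\end{proof}

\section{Loss of memory for random diffeomorphisms}
\label{sec:chain}

In this section, we prove an abstract result that does not involve $T$ or $\eps$. Fix $\delta\in(0,\frac12)$ and write $\|\phi\|=\|\phi\|_{-\delta}$. If $u$ is a function of variables $\omega_1,\dots,\omega_K$, then $\osc_iu$ denotes the supremum of the distance between two values of $u$ at points that differ only in~$\omega_i$.

\begin{defn} \label{def:chain}
Let $R\ge2$, $\zeta\in(0,\frac12)$, and let $\Phi$ be a random element of $\cD$ with $[\Phi]\le R$. A {\em $(\Phi,R,\zeta)$-chain} consists of independent discrete random variables $\omega_1,\dots,\omega_K$, a set of {\em free} indices in $\{1,\dots,K\}$, and diffeomorphisms $G_k\in\cD$ and weights $w_k:\T^d\to[-1,1]$ depending on $(\omega_1,\dots,\omega_K)$, such that for $1\le k\le K$,
\begin{itemize}
\item[(i)] $[G_k]\le R$ and $\Lip w_k\le1$.
\item[(ii)] For $i\neq k$, we have $\osc_iG_k\le\zeta^{|i-k|}$ in $C^1$ and $\osc_iw_k\le\zeta^{|i-k|}$ in $C^0$.
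\item[(iii)] If $k$ is free, then $w_k\equiv1$. Moreover, for all values of the $\omega_i$ with $i\neq k$, the law of $G_k$ is within $\zeta$ of the law of $\Phi$ in the Prokhorov metric for the $C^1$ distance.
\end{itemize}
\end{defn}

Define $L_k\phi=G_{k*}(w_k\phi)$ and $L_{k,l}=L_l\cdots L_{k+1}$. Let $\cN(k,l)$ be the number of indices in $(k,l]$ that are not free. Let $k^*$ be the least $l>k$ with $w_l\not\equiv1$ (and $k^*=\infty$ if there is none). A {\em field} is a function $u$ of $(\omega_1,\dots,\omega_K)$ with values in $H^{-\delta}$. It is {\em centred} if $\int u=0$ for all values of the variables. Given $\Gamma\ge2$, define
\[
\|u\|_{(k)}=\sup\|u\|+\sum_{i>k}\Gamma^{i-k}\osc_iu.
\]

\begin{thm} \label{thm:chain}
There exist $\kappa_0,C_1>0$, depending only on $d$ and $\delta$, with the following property. Suppose that $[\Phi]\le R$ and
\begin{align} \label{eq:Phi}
A(\Phi)B(\Phi)\le\kappa_0^2, \qquad \|\E\,\Phi_*\phi\|\le\kappa_0\|\phi\| \quad\text{whenever $\textstyle\int\phi=0$.}
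\end{align}
Then there exist $\Gamma\ge2$ and $\zeta\in(0,\frac{1}{2\Gamma}]$ such that for every $(\Phi,R,\zeta)$-chain, every $0\le k\le K$ and every centred field $u$,
\[
\Big|\E\int L_{k,K}u\Big|\le\|u\|_{(k)}\max_{k^*\le l\le K}\lambda(k,l),
\qquad \lambda(k,l)=2^{-(l-k)}R^{C_1\cN(k,l)}.
\]
\end{thm}

We begin with some elementary bounds. There is a power $R_0\ge R^{d+3}$ of $R$, with exponent depending only on $d$, such that
\begin{align} \label{eq:L}
\|L_k\|_{H^s\to H^s}\le R_0 \quad (|s|\le1), \qquad
\osc_iL_k\le R_0\zeta^{|i-k|} \;\text{ as a map $H^1\to H^0$} \quad(i\neq k).
\end{align}
The first bound follows from the chain rule, duality and interpolation. The second follows from $\|g_*-g'_*\|_{H^1\to H^0}\le R^C\|g-g'\|_{C^1}$ for $[g],[g']\le R$. This is trivial if $\|g-g'\|_{C^1}>\frac1{2R}$. Otherwise, differentiate $g_{s*}\phi$ along $g_s=(1-s)g+sg'\in\cD$. Consequently, as maps $H^1\to H^0$,
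\begin{align} \label{eq:Losc}
\osc_iL_{k,l}\le(l-k)R_0^{l-k}\zeta^{i-l} \quad\text{for $i>l$.}
\end{align}

\subsection{High frequencies}

\begin{lemma} \label{lem:high}
There exists $C_0\ge1$, depending only on $d$ and $\delta$, with the following property. Let $G\in\cD$ and $w:\T^d\to[-1,1]$ be random with $[G]\le M$ and $\Lip w\le M$, where $M\ge2$. Let $\Xi>1$, and let $\phi$ be nonrandom with $\hat\phi(k)=0$ for $\langle k\rangle<\Xi$. Then
\[
\|\E\,G_*(w\phi)\|\le C_0\big\{(A(G)B(G))^{\frac12}+M^{C_0}\Xi^{-\frac\delta2}\big\}\|\phi\|.
\]
\end{lemma}

\begin{proof}
We may suppose that $\phi$ is smooth. By duality, we must estimate $I(\psi)=\E\int w\phi\;\psi\circ G$ for smooth $\psi$. All constants in this proof depend only on $d$ and $\delta$.

Choose $r_0=c_0M^{-2}$ with $c_0$ so small that $|DG(x+z)DG(x)^{-1}-I|\le\frac12$ for $|z|\le2r_0$. Let $\chi$ be a fixed smooth bump function, rescaled so that it is supported in $\{|z|\le r_0\}$ and $\int\chi^2=1$. For $x\in\T^d$, define functions of $z\in\R^d$ by
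\[
\phi_x(z)=\chi(z)\phi(x+z), \qquad \psi_x(z)=\chi(z)w(x+z)\psi(G(x+z)).
\]
Then $I(\psi)=\E\int_{\T^d}\int_{\R^d}\phi_x\psi_x\,dz\,dx$. Write $J=DG(x)$. By Plancherel and Cauchy-Schwarz, $|I(\psi)|^2\le I_1I_2$ where
\[
I_1=\E\iint|J^{-\top}\xi|^{-2\delta}|\hat\phi_x(\xi)|^2\,d\xi\,dx, \qquad
I_2=\E\iint|J^{-\top}\xi|^{2\delta}|\hat\psi_x(\xi)|^2\,d\xi\,dx.
\]

First, we estimate $I_1$. Note that $\phi_x$ is nonrandom and $\int|\hat\phi_x(\xi)|^2\,dx=\sum_k|\hat\phi(k)|^2|\hat\chi(\xi-k)|^2$. Also $|\hat\chi(\xi)|^2\ll|\xi|^{-d}$ uniformly in $r_0$. Splitting the integral at $|\xi|=\frac12|k|$, we obtain $\int|\xi|^{-2\delta}|\hat\chi(\xi-k)|^2\,d\xi\ll|k|^{-2\delta}$ for $k\ne0$. Hence $I_1\ll B(G)\|\phi\|^2$.

Second, we estimate $I_2$. By Plancherel and a linear substitution, $\int|J^{-\top}\xi|^{2\delta}|\hat\psi_x|^2\,d\xi$ is a constant multiple of
\begin{align} \label{eq:gag}
\iint|\psi_x(z)-\psi_x(z')|^2\,\frac{|\det J|}{|J(z-z')|^{d+2\delta}}\,dz'\,dz.
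\end{align}
Set $\tilde\psi(z)=\psi(G(x+z))$. The region $|z-z'|>r_0$ contributes at most $M^C\int_{|z|\le2r_0}|\tilde\psi|^2$. In the remaining region we may suppose that $|z|,|z'|\le2r_0$, and
\[
|\psi_x(z)-\psi_x(z')|\le|\chi(z)||\tilde\psi(z)-\tilde\psi(z')|+M^C|z-z'||\tilde\psi(z')|.
\]
The last term again contributes at most $M^C\int_{|z|\le2r_0}|\tilde\psi|^2$. By the choice of $r_0$, we have $|G(x+z)-G(x+z')|\le\frac32|J(z-z')|$ and $|\det J|\le2^d|\det DG(x+z')|$. Substituting $z''=G(x+z')-G(x+z)$, we find that the other term contributes
\[
\ll\int\chi(z)^2S(G(x+z))\,dz, \quad\text{where}\quad S(x)=\int_{\R^d}\frac{|\psi(x+z'')-\psi(x)|^2}{|z''|^{d+2\delta}}\,dz''.
\]
Now $\E\int S\circ G=\int S\;\E\,G_*1\ll A(G)\|\psi\|_\delta^2$. Integrating~\eqref{eq:gag} over $x$ and taking expectations, we obtain $I_2\ll A(G)\|\psi\|_\delta^2+M^C\|\psi\|_0^2$.

Finally, write $\psi=\psi'+\psi''$ where $\psi'$ contains the frequencies with $\langle k\rangle\le\Xi^{\frac12}$. Apply the above to $\psi''$, using $\|\psi''\|_0\le\Xi^{-\frac\delta2}\|\psi\|_\delta$ and $B(G)\le M$. For $\psi'$, use
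\[
|I(\psi')|\le M^C\|\phi\|_{-1}\|\psi'\|_1\le M^C\Xi^{-\frac12(1-\delta)}\|\phi\|\|\psi\|_\delta.
\]
The result follows since $\delta<\frac12$.
\end{proof}

Fix a reference value for each variable of a chain. To {\em freeze} a variable is to replace it by its reference value.

\begin{prop} \label{prop:AB}
Assume~\eqref{eq:Phi} and let $\zeta$ be sufficiently small, depending on $\Phi$ and $R$. Let $G=G_n\circ\dots\circ G_1$, where the variables with indices in $\cW\subset[1,n]$ are random and the others have arbitrary fixed values. If $\cW$ contains $n'$ free indices, then $(A(G)B(G))^{\frac12}\le(2\kappa_0)^{n'}R_0^{n-n'}$.
\end{prop}

\begin{proof}
For $z=(x,\xi)$ with $|\xi|=1$, set $q(g,z)=|Dg(x)^{-\top}\xi|^{-2\delta}\le R_0$. Let $z_k$ be the orbit of $z_0$ under the action of $G_1,G_2,\dots$ on unit covectors. Then $q(G,z_0)=\prod_{k=1}^nq(G_k,z_{k-1})$. On $\{[g]\le R\}$ with the $C^1$ distance, both the action and $\log q$ are Lipschitz in $(g,z)$, with a constant $C_R$.

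Obtain $z_{k-1}^\circ$ from $z_{k-1}$ by freezing $\omega_i$ for $i\ge k$, and $G_k^\circ$ from $G_k$ by freezing $\omega_i$ for $i>k$. By Definition~\ref{def:chain}(ii), $\|G_k-G_k^\circ\|_{C^1}\le2\zeta$ and
\[
|z_{k-1}-z_{k-1}^\circ|\le\sum_{l<k}2(C_R\zeta)^{k-l}\le4C_R\zeta.
\]
Hence $q(G_k,z_{k-1})\le\sqrt2\,q(G_k^\circ,z_{k-1}^\circ)$ for small $\zeta$. We use this bound when $k\in\cW$ is free, and the bound $R_0$ otherwise. The factor $q(G_k^\circ,z_{k-1}^\circ)$ does not depend on $\omega_i$ for $i>k$, and $z_{k-1}^\circ$ does not depend on $\omega_k$. By Definition~\ref{def:chain}(iii), its average over $\omega_k$ is at most $\sqrt2B(\Phi)$ for small $\zeta$. Integrating out $\omega_n,\dots,\omega_1$ in this order gives $B(G)\le(2B(\Phi))^{n'}R_0^{n-n'}$.

Next, $(G_*1)(x)=\prod_{k=1}^n(G_{k*}1)(x_k)$ where $x_n=x$ and $x_{k-1}=G_k^{-1}x_k$. The same argument with time reversed gives $A(G)\le(2A(\Phi))^{n'}R_0^{n-n'}$.
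\end{proof}

\subsection{Summing over frequency bands}

\begin{pfof}{Theorem~\ref{thm:chain}}
Set $\kappa=\frac1{100}$ and $\kappa_0=\kappa/(5C_0)$. Choose $C_1$ so that $R_1=R^{C_1}\ge R_0/\kappa_0$ for all $R\ge2$. Then choose $\sigma\in(0,\frac14)$, $\Xi\ge R_0$, $\Gamma\ge2$ and $\vartheta\in(0,1)$, in this order, so that
\[
R_1^{2\sigma}\le2, \qquad R_0^{C_0}\Xi^{-\frac\delta2}\le\kappa_0, \qquad 3\Xi^5\Gamma^{-\sigma}\le\kappa, \qquad (\Xi^6/\kappa)^\vartheta\le2.
\]
Finally, $\zeta$ is taken sufficiently small; in particular $\Gamma\zeta^\vartheta\le\frac15$.

Let $\E_{>k}$ denote the average over $\omega_{k+1},\dots,\omega_K$. Let $e(k)$ be the least constant such that $|\E_{>k}\int L_{k,K}u|\le e(k)\|u\|_{(k)}$ for all centred $u$ and all values of $\omega_1,\dots,\omega_k$. Since $u$ is arbitrary, this inequality remains true if different values of $\omega_1,\dots,\omega_k$ are used in $u$ and in $L_{k,K}$. Since $|\int L_{k,K}1|\le1$, it holds for noncentred $u$ with $e(k)+1$ in place of $e(k)$. If $k^*=\infty$, then $e(k)=0$. Otherwise, we claim that
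\begin{align} \label{eq:rec}
e(k)\le\tfrac12\max_{k<l\le K}\lambda(k,l)\big(e(l)+1_{\{l\ge k^*\}}\big).
\end{align}
As $\lambda(k,l)\lambda(l,l')=\lambda(k,l')$, backward induction then gives $e(k)\le\max_{l\ge k^*}\lambda(k,l)$, which proves the theorem.

To prove the claim, fix the first $k$ variables and renumber so that $k=0$. Let $u$ be centred with $\|u\|_{(0)}\le1$. Write $u=\sum_{j\ge0}u_j$ where $u_j$ contains the frequencies with $\Xi^j\le\langle\xi\rangle<\Xi^{j+1}$. Each $u_j$ is centred and $\|u_j\|_{(0)}\le1$. Using~\eqref{eq:L} with $s=-1$,
\begin{align} \label{eq:tail}
\Big|\int L_{0,K}\sum_{j>K}u_j\Big|\le R_0^K\Xi^{-\frac K2}\le\tfrac14\lambda(0,K).
\end{align}

Now fix $0\le j\le K$. Set $n=\max\{j,1\}$, $m=[\sigma n]$ and $\cW=(m,n-m]$. On the $j$th band, $\|\cdot\|_1\le\Xi^{3n}\|\cdot\|$. Obtain $\phi$ from $u_j$ by freezing $\omega_i$ for $i>m$, so $\|u_j-\phi\|\le\Gamma^{-\sigma n}$. For $l>n$, obtain $L_l'$ from $L_l$ by freezing the variables in $\cW$. Let $\E_\cW$ be the average over these variables, and define
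\[
U=L_{0,n}(u_j-\phi), \qquad U_n=\E_\cW L_{0,n}\phi, \qquad U_l=(L_l-L_l')L_{0,l-1}\phi \quad(l>n).
\]
Since $L_{n,K}=L'_{n,K}+\sum_{l>n}L'_{l,K}(L_l-L_l')L_{n,l-1}$, and $L'_{n,K}$ does not depend on the variables in $\cW$,
\begin{align} \label{eq:duhamel}
\E\int L_{0,K}u_j=\E\int L_{n,K}U+\sum_{l=n}^K\E\int L'_{l,K}U_l.
\end{align}
The field $U_l$ is centred if $l<0^*$, and $U$ is centred if $n<0^*$.

First, we estimate $U$. By~\eqref{eq:L} and~\eqref{eq:Losc}, $\|U\|\le\Xi^n\Gamma^{-\sigma n}$, and for $i>n$,
\[
\osc_iU\le\Xi^n\osc_iu_j+n\Xi^{4n}\Gamma^{-\sigma n}\zeta^{i-n}.
\]
Also $\sum_{i>n}\Gamma^{i-n}\osc_iu_j\le\Gamma^{-n}$. Hence $\|U\|_{(n)}\le3\Xi^{5n}\Gamma^{-\sigma n}\le25^{-n}\lambda(0,n)$.

Second, we show that
\begin{align} \label{eq:Ul}
\sup\|U_l\|\le S_l=\kappa^lR_1^{\cN(0,l)} \quad\text{for $n\le l\le K$.}
\end{align}
If $l>n$, then the distance from $l$ to $\cW$ is $l-n+m\ge\frac12\sigma l$. By~\eqref{eq:L}, $\|U_l\|\le2(\Xi^4\zeta^{\sigma/2})^l\le\kappa^l$ for small $\zeta$. It remains to consider $l=n$.

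Suppose that $j=0$, so $n=1$, $\cW=\{1\}$ and $\phi$ is nonrandom. If the index $1$ is free, then Definition~\ref{def:chain}(iii) and~\eqref{eq:Phi} give $\|U_1\|\le\kappa_0+O(\Xi^4\zeta)\le\kappa$. Otherwise $\|U_1\|\le R_0\le\kappa R_1$.

Suppose that $j=n\ge1$. Then $L_{0,n}\phi=G_*(w\phi)$, where $G=G_n\circ\dots\circ G_1$, $|w|\le1$ and $[G],\Lip w\le R_0^n$. Moreover, $\phi$ does not depend on the variables in $\cW$. The number $n'$ of free indices in $\cW$ satisfies $n-n'\le2\sigma n+\cN(0,n)$. By Lemma~\ref{lem:high} and Proposition~\ref{prop:AB},
\[
\|U_n\|\le C_0\big\{(2\kappa_0)^nR_1^{n-n'}+R_0^{C_0n}\Xi^{-\frac{\delta n}2}\big\}\le C_0\big\{(4\kappa_0)^nR_1^{\cN(0,n)}+\kappa_0^n\big\}\le S_n.
\]
This proves~\eqref{eq:Ul}.

Third, we estimate the oscillations of $U_l$. For $i>l$, the field $\phi$ does not depend on $\omega_i$, so~\eqref{eq:Losc} gives $\osc_iU_l\le\Xi^{6l}\zeta^{i-l}$. Combining this with~\eqref{eq:Ul} and $S_l\ge\kappa^l$,
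\[
\osc_iU_l\le2S_l\min\{1,(\Xi^6/\kappa)^l\zeta^{i-l}\}\le2^{l+1}S_l\,\zeta^{\vartheta(i-l)}.
\]
Hence $\|U_l\|_{(l)}\le2^lS_l=25^{-l}\lambda(0,l)$.

By~\eqref{eq:duhamel}, the contribution of $u_j$ is therefore at most $3\cdot25^{-n}$ times the maximum in~\eqref{eq:rec}. These coefficients have sum $3(\frac1{25}+\frac1{24})<\frac14$. Together with~\eqref{eq:tail} and $K\ge0^*$, this proves~\eqref{eq:rec}.
\end{pfof}

\section{Mixing for fast-slow systems}
\label{sec:fs}

In this section, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:unif}. Both are consequences of the next estimate. Define $\mu_n=(F_\eps^n)_*\mu_0$.

\begin{lemma} \label{lem:key}
There exist $\rho,\eps_0,C>0$ such that for all $\eps\le\eps_0$, all $M,n\ge0$ and all $\|\Psi_1\|_\cH,\|\Psi_2\|_\cH\le1$,
\[
\big|\mu_M(\Psi_1\;\Psi_2\circ F_\eps^n)-\mu_m(\Psi_1)\,\mu_{n-n'}(\Psi_2)\big|\le Cr(\eps^2n),
\]
where $m=\min\{M,[n/\rho]\}$ and $n'=[n/2]$.
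\end{lemma}

\begin{pfof}{Theorem~\ref{thm:main}}
Taking $\Psi_1=1$ and comparing a general $M$ with $M=0$, we obtain
\begin{align} \label{eq:cauchy}
|\mu_{M+n}(\Psi)-\mu_n(\Psi)|\ll\|\Psi\|_\cH\,r(\eps^2n).
\end{align}
Each $\mu_n$ has marginal $\mu$, and so is a positive functional of norm one on $L^1(\mu;C(\T^d))$. Since $\cH$ is dense in this space, $\mu_n$ converges on the whole space to a probability measure $\nu_\eps$. The space is preserved by composition with $F_\eps$, so $\nu_\eps$ is invariant. By~\eqref{eq:cauchy} and Lemma~\ref{lem:key},
\begin{align} \label{eq:two}
\big|\mu_M(\Psi_1\;\Psi_2\circ F_\eps^n)-\mu_M(\Psi_1)\,\nu_\eps(\Psi_2)\big|\ll\|\Psi_1\|_\cH\|\Psi_2\|_\cH\,r(\eps^2n)
\end{align}
uniformly in $M$. The cases $M=0$ and $M\to\infty$ give part (b), and mixing follows by density.

If $\Psi\in\cH$ and $\nu_\eps(\Psi)=0$, then by~\eqref{eq:two} and summability of $r$, the averages $n^{-1}\sum_{j<n}\Psi\circ F_\eps^j$ have second moment at most $C_\eps n^{-1}$ under $\mu_0$. They tend to zero almost everywhere along the squares, and hence along the full sequence since $\Psi$ is bounded. Countably many $\Psi\in\cH$ determine weak convergence, so part (a) follows.
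\end{pfof}

\begin{pfof}{Corollary~\ref{cor:unif}}
We may suppose that $\psi$ is Lipschitz. Apply Theorem~\ref{thm:main}(b) with $\Psi_1$ equal to the density of $x_0$. For $\eps^2n\ge t$, this shows that $\E\,\psi(x_n)$ is within $Cr(t)$ of $\nu_\eps(\psi)$. Also, $\E\,\psi(X(s))$ converges to the stationary mean as $s\to\infty$. For $\eps^2n\le t$, use Lemma~\ref{lem:homog}. Now let $\eps\to0$ and then $t\to\infty$.
\end{pfof}

To prove Lemma~\ref{lem:key}, we cut the tiling into independent blocks in Subsection~\ref{sec:blocks} and obtain a chain by conditioning in Subsection~\ref{sec:cond}.

\subsection{Independent blocks}
\label{sec:blocks}

Fix $\delta$ as in Proposition~\ref{prop:limit}, and fix $t$ as in that proposition with $\kappa=\frac14\kappa_0^2$. Let $S=\sup_{s\le t}[\Phi_s]$, which has moments of all orders. Choose a large number $\rho$ with $\P(S=\rho)=0$ and $\P(S>\rho)\le\frac13\rho^{-3}$. Let $\Phi$ be $\Phi_t$ conditioned on $\{S\le\rho\}$, and let $R=\rho^4$. Then~\eqref{eq:Phi} holds for all large $\rho$, because $\E(S^C1_{\{S>\rho\}})\to0$ for every $C$. Finitely many further lower bounds on $\rho$, independent of $\eps$, are imposed below. Let $\Gamma$ and $\zeta$ be given by Theorem~\ref{thm:chain}. From now on, $\eps$ is sufficiently small depending on these choices.

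Fix $\alpha\in(\frac2p,1)$, and call a letter {\em long} if its height exceeds $\eps^{-\alpha}$. For a word $\omega$, let $h(\omega)$ be its total height. Let $g(\omega)$ be the map across $\omega$ in the tiling where $\omega$ is surrounded by copies of one fixed letter.

\begin{prop} \label{prop:boundary}
Suppose that $\omega$ has no long letters. In any tiling containing $\omega$, the map across $\omega$ equals $H'\circ g(\omega)\circ H$, where $H$ and $H'$ are within $O(\eps^{1-\alpha})$ of $\Id$ in $C^2$. The implied constant is independent of $\omega$.
\end{prop}

\begin{proof}
First change only the tiles to the left of $\omega$. Let $g_i$ and $g_i'$ be the maps across the $i$th letter before and after the change, and set $H_i=(g_i\circ\dots\circ g_1)^{-1}\circ g_i'\circ\dots\circ g_1'$. By~\eqref{eq:crude1} and~\eqref{eq:crude2}, $\|g_i^{-1}\circ g_i'-\Id\|_{C^2}\ll\eps^{1-\alpha}\theta^i$ and hence
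\[
\|H_i-H_{i-1}\|_{C^2}\ll\eps^{1-\alpha}\theta^i\exp(C\eps^{1-\alpha}i).
\]
Summing over $i$ gives the estimate for $H$. Changing the tiles to the right gives $H'$ in the same way.
\end{proof}

Let $N$ be the largest multiple of $D$ not exceeding $t\eps^{-2}$. Starting at the beginning of a tile, read letters until the word $\omega$ read so far satisfies at least one of
\[
\text{(1) its last letter is long,}\qquad \text{(2) $[g(\omega)]>\rho$,}\qquad \text{(3) $h(\omega)\ge N$.}
\]
We call this word a {\em block}. Successive blocks are independent and identically distributed.

If only rule (3) is used, then by the renewal theorem the law of the overshoot $h(\omega)-N$ converges as $\eps\to0$ to a law $(q_o)$, and $q_o>0$ for every value $o$ that can occur. Fix $o_*$ with $\sum_{o>o_*}q_o\le\frac13\rho^{-3}$. A block is {\em good} if it satisfies neither (1) nor (2), and $h(\omega)\le N+o_*$. Otherwise it is {\em bad}.

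\begin{prop} \label{prop:block}
For small $\eps$, a block is bad with probability at most $\rho^{-3}$. For each possible $o\le o_*$, the law of $g(\omega)$, given that $\omega$ is good and $h(\omega)=N+o$, converges weakly in $C^1$ to the law of $\Phi$.
\end{prop}

\begin{proof}
Start at the first tile beginning at a time $n_0\ge0$, and let $\omega$ be the word stopped by rule (3) alone. It contains a long letter with probability $O(N\eps^{\alpha p})\to0$. Let $S_\eps$ be the maximum of $[g(\omega')]$ over all prefixes $\omega'$ of $\omega$, including $\omega$ itself. The law of $n_0$ does not depend on $\eps$. By~\eqref{eq:crude1} and Propositions~\ref{prop:flow} and~\ref{prop:boundary}, the pair $(S_\eps,g(\omega))$ converges weakly to $(S,\Phi_t)$.

If we stop at height $N-[\eps^{-\frac12}]$ instead, then the pair changes by $o(1)$ in probability, and the overshoot of the shorter word is tight. By the renewal theorem, the conditional law of $h(\omega)-N$ given the shorter word converges in probability to $(q_o)$. Hence $h(\omega)-N$ is asymptotically independent of $(S_\eps,g(\omega))$. Both assertions follow since $\P(S=\rho)=0$.
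\end{proof}

Next, we divide blocks into {\em pieces}. A good block is a single {\em good} piece. A bad block $\omega'\ell$ with last letter $\ell$ is divided into {\em bad} pieces, namely $\omega'$ (if nonempty) and $\lceil\eps h(\ell)\rceil$ intervals of length at most $\lceil\eps^{-1}\rceil$ covering $\ell$. Every piece has length at most $2N$. By the stopping rule, \eqref{eq:crude1} and Proposition~\ref{prop:boundary}, the map across an initial segment of a piece has size at most $2\rho$, whatever the surrounding tiles. Hence the map across any subinterval of a piece has size at most $2(2\rho)^3\le R$.

Let $Y$ be the number of bad pieces in a block. Then $Y\le2\cdot1_{\{\rm bad\}}+\eps h(\ell)1_{\{\ell\ \rm long\}}$, where $\ell$ is one of the first $N$ letters read. Since $N\eps^p\to0$, we have, uniformly in small $\eps$,
\begin{align} \label{eq:Y}
\E\,Y\le3\rho^{-3}, \qquad \P(Y>s)\ll s^{-p}, \qquad\text{and}\quad \E\,e^Y\ll1 \;\text{ for exponential tails.}
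\end{align}

\subsection{Passing from blocks to a chain}
\label{sec:cond}

Fix $M$, $n$, $\Psi_1$, $\Psi_2$, $m$, $n'$ as in Lemma~\ref{lem:key}, and set $n_*=\lceil n/N\rceil$. We may suppose that $n_*$ exceeds any given constant, since otherwise the lemma is trivial.

We work on the time interval $[-M,\infty)$. Divide the part of the tile containing $-M$ that lies in this interval into bad pieces of length at most $\lceil\eps^{-1}\rceil$, as above. Divide the subsequent tiles into blocks and pieces. Each piece containing one of the times $-m,0,n',n$ is now declared bad and is cut so that a piece starts at that time. This creates at most eight new bad pieces. Number the pieces $1,2,\dots,K$, where piece $K$ starts at time $n$.

Call an index $k\le K$ {\em free} if for every integer $j\ge0$, at most $\frac j4$ of the pieces with indices in $[k-j,k+j]\cap[1,K]$ are bad. In particular, a free piece and its neighbours are good.

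\begin{prop} \label{prop:env}
Outside an event of probability $O(r(\eps^2n))$, uniformly in $M$,
\begin{align} \label{eq:env}
\cN(k,K)\le100\rho^{-2}\max\{K-k,n_*\} \quad\text{for all $0\le k\le K$.}
\end{align}
\end{prop}

\begin{proof}
Let $n_1\ge n$, and set $J=[4n_1/N]$ and $n_2=\max\{n-n_1,-M\}$. The blocks starting at or after time $n_2$ are independent and identically distributed. By~\eqref{eq:Y} and the Fuk-Nagaev inequality~\cite{Nagaev} (Chernoff's inequality for exponential tails), the first $J$ of them contain at most $4\rho^{-3}J$ bad pieces, outside an event of probability $O(r(J))$. In that case at least half of these blocks are good, so they extend beyond time $n$.

The block (or initial tile) containing $n_2$ has at most $2+\eps h(\ell)$ pieces, where $\ell$ is the label of a tile meeting $[n_2,n_2+N]$. The probability that some such tile has $\eps h(\ell)>\rho^{-3}J$ is $O((\eps/J)^{p-1}+N(\eps/J)^p)$, or $O(Ne^{-cJ/\eps})$ for exponential tails. This is again $O(r(J))$. Summing these probabilities over $n_1=2^in$, $i\ge0$, we see that outside an event of probability $O(r(\eps^2n))$, at most $48\rho^{-3}n_1/N\le\rho^{-2}n_1/N$ bad pieces meet $[n-n_1,n]$, for every $n_1\ge n$. Since pieces have length at most $2N$,
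\begin{align} \label{eq:bad}
\text{at most $2\rho^{-2}j$ of the last $j$ pieces are bad, for every $j\ge n_*$.}
\end{align}

Now let $j\ge n_*$, and let $k\in(K-j,K]$ not be free. Some interval $[k-j',k+j']$ contains more than $\frac14j'$ bad indices, and hence at least $\frac1{12}(2j'+1)$ of them. We have $j'<j$, since otherwise~\eqref{eq:bad} fails for the last $2j'$ pieces. So these intervals lie to the right of $K-2j$. Choose a subfamily with the same union and multiplicity at most two. By~\eqref{eq:bad}, the union has at most $24\cdot4\rho^{-2}j$ elements, which proves~\eqref{eq:env}.
\end{proof}

Now condition on the tiles preceding the first block, on the heights of all blocks, on which blocks are good, and on the words in all blocks other than the free pieces. This determines the pieces and the free indices. The words $\omega_k$ in the free pieces remain independent, each distributed as a good block of prescribed height. For the other indices, take $\omega_k$ to be constant.

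Let $G_k$ be the map across piece $k$, and let $k_1$ be the index of the piece starting at time $0$. Define $w_{k_1}=\Psi_1(\cdot,y_0)$, $w_K=\Psi_2(\cdot,y_n)$, and $w_k\equiv1$ otherwise.

\begin{prop} \label{prop:ischain}
For $\eps$ sufficiently small, independent of $M$, $n$ and the conditioning, these data form a $(\Phi,R,\zeta)$-chain.
\end{prop}

\begin{proof}
Condition (i) was verified above. Condition (iii) follows from Propositions~\ref{prop:boundary} and~\ref{prop:block}, as there are only finitely many overshoots to consider.

For condition (ii), we may suppose that $i$ is free. If $|i-k|=1$, then piece $k$ is a good block and $w_k\equiv1$, so Proposition~\ref{prop:boundary} applies. If $|i-k|=j\ge2$, then at least $\frac34(j-1)\ge\frac13j$ good pieces lie strictly between $i$ and $k$. Each of them contains at least $N\eps^\alpha$ tiles. By~\eqref{eq:crude2} and Proposition~\ref{prop:code}(b), the oscillations of $G_k$ and $w_k$ are
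\[
\ll e^{C\eps N}\theta^{\frac13jN\eps^\alpha}.
\]
Since $\alpha<1$, this is at most $\zeta^j$ for small $\eps$.
\end{proof}

\begin{pfof}{Lemma~\ref{lem:key}}
Let $k_0$ and $k_2$ be the numbers of pieces before times $-m$ and $n'$ respectively. Define $u=L_{k_0,k_1}1$ and
\[
Z_1=\int u=\int_{\T^d}\Psi_1(f_{-m,0}x,y_0)\,dx, \qquad Z_2=\int L_{k_2,K}1=\int_{\T^d}\Psi_2(f_{n',n}x,y_n)\,dx.
\]
By Proposition~\ref{prop:code}(a), the unconditional expectations of $\int L_{0,K}1$, $Z_1$ and $Z_2$ are $\mu_M(\Psi_1\;\Psi_2\circ F_\eps^n)$, $\mu_m(\Psi_1)$ and $\mu_{n-n'}(\Psi_2)$. All three variables are bounded by $1$.

First, we compare $\int L_{0,K}1$ with $Z_1Z_2$. By telescoping,
\begin{align} \label{eq:tele}
L_{0,K}1-Z_1L_{k_2,K}1={}&\sum_{k=1}^{k_0}L_{k,K}(G_{k*}1-1)+L_{k_1,K}(u-Z_1) \nonumber \\
&+\sum_{k=k_1+1}^{k_2}L_{k,K}\big(Z_1(G_{k*}1-1)\big).
\end{align}
Each operator on the right is applied to a centred field. We estimate the conditional expectations of the integrals by Theorem~\ref{thm:chain}, on the event~\eqref{eq:env}. Free pieces have length at least $N$, so~\eqref{eq:env} implies for large $\rho$ that
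\[
K-k_1\le2n_*, \qquad K-k_0\le4n_*, \qquad k_1-k_0\le m/N+400\rho^{-2}n_*\le2n_*/\rho.
\]
We take $\rho$ so large that $R^{700C_1/\rho}\le2^{\frac12}$ and $(2R_0)^{2/\rho}\le2^{\frac1{16}}$. This is possible since $R$ and $R_0$ are fixed powers of $\rho$. Note that $\|G_{k*}1-1\|_{(k)}\ll1$ by~\eqref{eq:L}.

If $1\le k\le k_0$, then $m=[n/\rho]$ and $k_1-k\ge n_*/(3\rho)$. By~\eqref{eq:env}, $\cN(k,K)\le700\rho^{-1}(k_1-k)$. Hence $\lambda(k,l)\le2^{-\frac12(k_1-k)}$ for all $l\ge k_1$. Since $k^*\ge k_1$, the first sum in~\eqref{eq:tele} contributes $O(2^{-n_*/(6\rho)})$.

If $k_1\le k\le k_2$, then $K-k\ge\frac14n_*$ and $k^*\ge K$. By~\eqref{eq:env}, $\lambda(k,K)\le2^{-\frac12(K-k)}$. By~\eqref{eq:L} and~\eqref{eq:Losc},
\[
\|Z_1\|_{(k)}\le\|u\|_{(k)}\le(2R_0)^{k_1-k_0}\le2^{n_*/16}.
\]
Hence the remaining terms contribute $O(2^{-n_*/16})$. Averaging over the conditioning and using Proposition~\ref{prop:env}, we obtain
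\[
\big|\mu_M(\Psi_1\;\Psi_2\circ F_\eps^n)-\E(Z_1Z_2)\big|\ll r(\eps^2n).
\]

Second, we show that $Z_1$ and $Z_2$ are almost uncorrelated. Obtain $\tilde Z_1$ from $Z_1$ by replacing all tiles to the right of the one containing $[n/6]$ by copies of the fixed letter. Obtain $\tilde Z_2$ from $Z_2$ by doing the same to the left of the tile containing $[n/3]$. By Proposition~\ref{prop:code}(c) and the large deviation bounds used above, there exists $c'>0$ such that each of $[0,n/6]$ and $[n/3,n/2]$ contains at least $c'n$ tiles, outside an event of probability $O(r(n))$. In that case,~\eqref{eq:crude2} gives $|Z_i-\tilde Z_i|\ll e^{C\eps n}\theta^{c'n}\ll r(n)$ for small $\eps$.

The label of the current tile and the position within it form a Markov chain. Along $D\Z$ it is stationary and aperiodic, and its strong mixing coefficients are $O(r(n))$ by the standard coupling of renewal processes~\cite{CDKM,Lindvall}. Hence $\operatorname{Cov}(\tilde Z_1,\tilde Z_2)\ll r(n)$. It follows that $\operatorname{Cov}(Z_1,Z_2)\ll r(n)\le r(\eps^2n)$, which completes the proof.
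\end{pfof}

\section{Examples}
\label{sec:ex}

We first give examples of fast dynamics. The rate $Ce^{-c\eps^2n}$ holds for mixing maps modelled by Young towers with exponential tails~\cite{Young98}. These include:
\begin{itemize}
\item Bernoulli shifts, uniformly expanding Markov maps, and Axiom~A attractors.
\item Collision maps of planar dispersing billiards with finite horizon.
\item Collet-Eckmann unimodal maps, and H\'enon maps with Benedicks-Carleson parameters~\cite{BY00}.
\end{itemize}
The intermittent map~\eqref{eq:LSV} has order $p=\frac1\gamma$. This gives the rate stated in the introduction, and the exponent is attained by observables depending only on $y$~\cite{Gouezel04}.

Next, we give examples of nondegenerate slow dynamics. Suppose that $\Sigma$ is invertible.
\begin{itemize}
\item Let $d=d'=1$ with $b$ nonvanishing, which is the periodic version of the setting in~\cite{AM19}. Then $V_0=\bar a-\frac12bb'\int_\Lambda v^2\,d\mu$, and the SDE is nondegenerate exactly when $V_0/b$ is not constant. An example is $x_{n+1}=x_n+\eps^2\sin2\pi x_n+\eps v(y_n)$.
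\item Let $d\ge2$, and let the columns of $b$ be the shears $e_i\sin2\pi x_j$ and $e_i\cos2\pi x_j$, $i\neq j$. At each point, their $1$-jets span the translations and the off-diagonal elementary matrices, and the latter generate $\mathfrak{sl}(d,\R)$. So (H1) holds. By Remark~\ref{rmk:H}(b), Theorem~\ref{thm:main} applies for every drift $a_\eps$, however dissipative, and whatever the resulting Lyapunov exponents.
\item If $d\ge2$ and $d'\ge4d-2$, then (H1) holds for an open dense set of $b$. Indeed, the $d'$-tuples that fail to span $\R^{2d-1}$ have codimension $d'-2d+2>2d-1$, so they are avoided by transversality.
\end{itemize}

Finally, we note that ellipticity of the SDE would not suffice. Let $T$ be the Bernoulli shift on two equiprobable symbols $\pm1$, let $v$ be the first symbol, and take $d=1$, $a_\eps=0$, $b=1$. Then (H1) holds and (H2) fails. For $\eps=1/j$ the quantity $jx\bmod1$ is conserved, so Theorem~\ref{thm:main}(a) fails. The product of this system with a nondegenerate one has an elliptic limit satisfying (H2), and the conclusion fails for the same reason.

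\end{document}
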